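\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\exc}{\mathrm{ex}}
\newcommand{\tier}{\mathrm{tier}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lshort}{L_{\mathrm{short}}}
\newcommand{\Lrich}{L_{\mathrm{rich}}}
\newcommand{\Lrest}{L_{\mathrm{rest}}}
\newcommand{\Lhot}{L_{\mathrm{hot}}}

\title{A nearly tight approximation for $k$-tier Flexible Graph Connectivity\\ by rounding all cuts at once}
\author{Claude}
\date{Autonomous unpublished manuscript}

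\begin{document}
\maketitle

\begin{abstract}
An instance of $k$-tier Flexible Graph Connectivity is a graph with edge costs, nested edge sets $E_1\subseteq\dots\subseteq E_k$, and requirements $q_1\le\dots\le q_k$. We seek a cheapest subgraph in which every cut has, for some $i$, at least $q_i$ edges of $E_i$. The case $k=2$ is $(p,q)$-Flexible Graph Connectivity. We determine the approximability for every fixed $k$ up to a factor $O(\log^2k)$: there is an $O(k\log^2 k)$-approximation, and a ratio of $(k-5)/2$ is NP-hard for $k\ge8$. The ratio depends neither on the size of the graph nor on the requirements.

The algorithm rests on a rounding theorem that needs no structure on the cuts to be covered. Every fractional graph $x$ with minimum cut at least one can be rounded, in randomized polynomial time, to an integral multigraph that costs $O(1)$ times as much and is at least as large as $x$ in \emph{every} cut. We derive this from a new analysis of independent sampling. The $\log n$ factor in Karger's sampling theorem can be traded for a fractional repair whose cost is a small fraction of the cost of $x$.
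\end{abstract}

\section{Introduction}\label{sec:intro}
This paper is about the $k$-tier Flexible Graph Connectivity problem, for which we first fix notation. Let $G=(V,E)$ be an undirected graph on $n\ge2$ vertices, possibly with parallel edges. A \emph{cut} is a non-empty proper subset $B$ of $V$. The set of edges with exactly one end-vertex in $B$ is $\delta(B)$, and $\delta_F(B):=\delta(B)\cap F$. The edges are arranged in nested tiers $E_1\subseteq\dots\subseteq E_k=E$, where $E_1$ holds the most reliable edges, and tier $i$ has a requirement $q_i$. A cut $B$ is \emph{deficient} in $F\subseteq E$ if $|\delta_F(B)\cap E_i|<q_i$ for every $i$.

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\textbf{$k$-tier FGC:}

\textbf{Given:} A graph $G=(V,E)$, costs $c:E\to\R_{\ge0}$, tiers $E_1\subseteq\dots\subseteq E_k=E$, and integers $1\le q_1\le\dots\le q_k$, such that no cut is deficient in $E$.

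\textbf{Goal:} Find a cheapest $F\subseteq E$ in which no cut is deficient.
\end{minipage}}
\end{center}

With $k=2$, $q_1=p$ and $q_2=p+q$, this is $(p,q)$-Flexible Graph Connectivity, or $(p,q)$-FGC. Adjiashvili, Hommelsheim, and M\"uhlenthaler \cite{AHM22} proposed the case $p=q=1$, and Boyd, Cheriyan, Haddadan, and Ibrahimpur \cite{BCHI24} the general one. Constant ratios were found for special values of $p$ or $q$; see \cite{BCHI24,BCGI24,CJ23,BCKS25}. For general $p$ and $q$, Ibrahimpur and V\'egh \cite{IV} obtained the ratio $O(\log n)$, and Chandrasekaran, Jiang, and Kalathur \cite{CJK-pq} recently obtained $(p+q)^{O(pq)}$. An absolute constant is stated as a goal in \cite{CK26}. The model with $k$ tiers was introduced independently in \cite{IV} and \cite{CJK-tier}. Both papers give an $O(k^2\log n)$-approximation for fixed $k$, and the LP of \cite{CJK-tier} has integrality gap at least $2k$.

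These bounds involve three kinds of parameters: the size of the graph, the requirements, and the number of tiers. The basic question is which of them the approximation ratio must depend on, and how. We show that only the number of tiers matters, and that the dependence is linear up to logarithmic factors.

\begin{theorem}\label{thm:tier}
There is a randomized algorithm for $k$-tier FGC that always returns a feasible solution and has expected cost $O(k\log^2(2k))\cdot OPT$. Its running time is polynomial for every fixed $k$. In particular, $(p,q)$-FGC has an $O(1)$-approximation with a constant independent of $p$ and $q$.
\end{theorem}

\begin{theorem}\label{thm:hard}
For every fixed $k\ge8$, it is NP-hard to approximate $k$-tier FGC within a factor of $(k-5)/2$.
\end{theorem}

To prove Theorem \ref{thm:tier}, we solve a rounding problem that makes no reference to tiers or requirements. For real edge-weightings $x$ and $y$ on the vertex set $V$, write
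\[
x\preceq y\quad\text{if}\quad x(\delta(B))\le y(\delta(B))\ \text{ for every cut } B.
\]
We identify an edge set with its indicator vector, and write $c(x):=\sum_ec_ex_e$. A \emph{connector} is a non-negatively weighted graph $h$ on $V$ with $h(\delta(B))\ge1$ for every cut $B$. Its edges need not belong to $E$, and they have no cost.

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\textbf{Cut-Rounding:}

\textbf{Given:} A graph $G=(V,E)$, costs $c:E\to\R_{\ge0}$, a vector $x\in[0,1]^E$, a connector $h$, and $\eta\in(0,1]$.

\textbf{Goal:} Find a cheap subset $F$ of the support of $x$ such that $x\preceq F+\eta h$.
\end{minipage}}
\end{center}

\begin{theorem}\label{thm:round}
There is a randomized polynomial-time algorithm for Cut-Rounding that always returns a feasible $F$ and satisfies $\Ex[c(F)]=O(c(x)/\eta)$.
\end{theorem}

The guarantee holds for all cuts simultaneously, and not only for near-minimum cuts. Hence it also applies to spanning network design with \emph{arbitrary} cut requirements.

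\begin{theorem}\label{thm:arbitrary}
Let $\lambda\ge1$, and let $x\in\R^E_{\ge0}$ satisfy $x(\delta(B))\ge\lambda$ for every cut $B$. In randomized polynomial time, we can find the following.
\begin{enumerate}
\item A vector $z\in\Z^E_{\ge0}$ with $x\preceq z$ and $\Ex[c(z)]\le(1+O(\lambda^{-1/24}))\,c(x)$.
\item If $x\in[0,1]^E$, then for any given $\gamma\ge1$, a set $F\subseteq E$ with $\Ex[c(F)]=O(\gamma)\,c(x)$ and $|\delta_F(B)|\ge\lfloor\min\{x(\delta(B)),\gamma\lambda\}\rfloor$ for every cut $B$.
\end{enumerate}
\end{theorem}

Thus, when edges may be duplicated, the LP with constraints $x(\delta(B))\ge f(B)$ has constant integrality gap for every function $f\ge1$, and the gap tends to one as $\min f$ grows. For example, we get an $O(1)$-approximation for single-commodity robust network design with a finite list of scenarios \cite{CJLLS16}, provided that the network is also required to be connected.

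The closest earlier results are the following. Jain's $2$-approximation \cite{Jain01} needs $f$ to be weakly supermodular, and the ratio $1+O(1/\lambda)$ of \cite{HKZ24} is for constant $f$. For arbitrary $f$, Karger's sampling theorem \cite{Kar99} loses a factor $1+O(\sqrt{\log n/\lambda}+\log n/\lambda)$. Lau and Zhou \cite{LZ22} dominate $x$ even spectrally, but pay an additive term of order $n\max_ec_e$, which they show to be unavoidable for spectral domination. The strong thin tree theorem \cite{OAI26} is a counterpart that bounds all cuts from above; we do not use it.

Theorems \ref{thm:round} and \ref{thm:arbitrary} come from the following statement about independent sampling.

\begin{theorem}\label{thm:sample}
There is a function $\kappa(\eps)=O(\eps^{-23})$ and a randomized polynomial-time algorithm with the following behavior. Given $G$, $c$, $x\in[0,1]^E$, a connector $h$, and $\eps\in(0,1/2]$, it returns a set $R\subseteq E$ and a vector $r\in[0,\kappa(\eps)]^E$, both supported on the support of $x$, such that
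\begin{enumerate}
\item $R$ contains each edge $e$ independently, with probability at most $x_e$,
\item $x\preceq R+r+\kappa(\eps)h$ always holds, and
\item $\Ex[c(r)]\le\eps\,c(x)$.
\end{enumerate}
\end{theorem}

\begin{remark}
We have not optimized constants or exponents, and they are very large. We do not know whether the factor $\log^2k$ between Theorems \ref{thm:tier} and \ref{thm:hard} can be removed. The factor $1/\eta$ in Theorem \ref{thm:round} is necessary, already for a single edge with $h_e=1$ and $x_e=2\eta\le 1$. So is the factor $\gamma$ in Theorem \ref{thm:arbitrary}. To see this, let $\gamma\ge2$ be an integer and $\lambda=1$. Take a large star of free edges with $x_e=1$, and give each a parallel unit-cost edge with $x_e=1/(\gamma-1)$. Every set of $\gamma-1$ leaves needs a unit-cost edge, so all but $\gamma-2$ of them must be bought.
\end{remark}

\subsection{Techniques}\label{sec:techniques}
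Earlier algorithms follow one of two routes. The first looks for structure in the deficient cuts, such as uncrossability \cite{CJ23}, pliability \cite{BCGI24}, or a representation by rooted minimum cuts \cite{CJK-pq}. The second samples edges independently and takes a union bound over cuts \cite{IV,CJK-tier}, which costs a factor $\log n$. We keep the sampling and drop the union bound. Sampling at a constant rate does leave cuts uncovered. However, these cuts can be repaired \emph{fractionally} at a small part of the original cost. We then sample from the repair, and continue. The costs of the rounds decrease geometrically.

Independent sampling can be carried out one binary digit at a time, and each digit amounts to putting random signs on a set of edges. Our structural result says that random signs can be repaired cheaply.

\begin{theorem}\label{thm:signs}
Let $L$ be a set of edges on $V$ with costs $c:L\to\R_{\ge0}$, let $T_0$ be any tree on the vertex set $V$, and let $a\ge16$ be a power of two. Let $\sigma\in\{-1,1\}^L$ be uniformly random. There is a randomized polynomial-time algorithm that computes from $\sigma$ a vector $r\in[0,3a^{13}]^L$ such that
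\[
\sigma\preceq r+2a^{23}\,T_0\ \text{ always},\qquad\text{and}\qquad \Ex[c(r)]\le 1300\,c(L)/a .
\]
\end{theorem}

Call the edges of $L$ \emph{links}. If all links have the same cost, the proof is short. Cut $T_0$ into subtrees that each contain many link ends, and contract them. The contracted graph has far more edges than vertices, so a spectral argument repairs it cheaply. The error made by contracting is charged to $T_0$. With general costs there are about $\log|L|$ scales, and charging $T_0$ once per scale would bring back the logarithm.

We avoid this by handing a new tree from each scale to the next, more expensive one. The new tree is a locally optimal Steiner tree on the ends of the more expensive links, and it may use a few links of the current scale. Local optimality gives a dichotomy. Almost every link of the current scale either has both ends in large pieces whose contraction is paid for by passing from the old tree to the new one, or runs parallel to a short stretch of the new tree. The first kind is handled spectrally. For the second kind, the errors of successive scales add up on each tree edge like a random walk. We reflect this walk inside a bounded interval, and we pay only when it is near the upper end.

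Several ingredients are borrowed. Rounding digit by digit goes back to discrepancy theory \cite{LSV86}. Repeated halving with occasional forced elements is the scheme of quasi-uniform sampling \cite{Var10,CGKS12}. Our spectral lemma is a variant of the barrier method \cite{BSS12} in the online form of Cohen, Musco, and Pachocki \cite{CMP20}. Paying for a cost scale by the drop of a tree-length potential is inspired by work on light spanners \cite{LS23}, and exchanging key paths is a standard local search move for Steiner trees. Our LP uses knapsack-cover inequalities \cite{CFLP00} and is a slight strengthening of the LP in \cite{CJK-tier}. We separate it as in \cite{IV,CJK-tier}.

\section{Cut and Tree Preliminaries}\label{sec:prelims}
All input numbers are rational, and $[k]:=\{1,\dots,k\}$. The relation $\preceq$ is transitive and is preserved by sums and by non-negative scaling. We use two known results on cuts. The first is the fractional form of the Nash-Williams--Tutte theorem.

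\begin{theorem}[{\cite[Chapter 51]{Sch03}}]\label{thm:packing}
Given a connector $h$, one can find in polynomial time a convex combination of spanning trees of $h$ that is at most $2h$ on every edge.
\end{theorem}

\begin{theorem}[\cite{NNI97}]\label{thm:enum}
Given a connector $h$ and $\alpha\ge1$, the cuts $B$ with $h(\delta(B))\le\alpha$ can be listed in time $n^{O(\alpha)}$ times a polynomial in the input size.
\end{theorem}

\begin{proposition}\label{prop:partition}
Let $s\ge1$ be an integer. A tree with maximum degree at most $3$ and at least $s$ nodes can be split into node-disjoint subtrees, each with between $s$ and $3s$ nodes, that cover all its nodes.
\end{proposition}
\begin{proof}
Root the tree at a leaf, so that every node has at most two children. While more than $3s$ nodes remain, remove a deepest rooted subtree with at least $s$ nodes. It has at most $2s-1$ nodes, so more than $s$ nodes are left.
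\end{proof}

The next lemma repairs random signs on a graph that has many more edges than nodes.

\begin{lemma}\label{lem:spectral}
Consider a graph with at most $\nu$ nodes and edges $u_1v_1,\dots,u_mv_m$, where loops and parallel edges are allowed. Let $a\ge2$, and let $\sigma\in\{-1,1\}^m$ be uniformly random. From $\sigma$ we can compute in polynomial time a vector $r\in[0,3]^m$ such that $\sum_j(\sigma_j-r_j)(y_{u_j}-y_{v_j})^2\le0$ for every real vector $y$, and $\Ex[\sum_jr_j]\le5m/a+4a^2\nu$.
\end{lemma}
\begin{proof}
Let $b_j$ be the difference of the unit vectors of $u_j$ and $v_j$. All matrices below are regarded as operators on the span of $b_1,\dots,b_m$, which has dimension at most $\nu$. Start with the positive definite operator $M_0:=\frac1a\sum_jb_jb_j^{\top}$. For $j=1,\dots,m$, let $\rho_j:=b_j^{\top}M_{j-1}^{-1}b_j$ and proceed as follows.
\begin{itemize}
\item If $\rho_j\le1/a$, set $r_j:=1/a$ and $M_j:=M_{j-1}-\sigma_jb_jb_j^{\top}$.
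\item Otherwise, call step $j$ \emph{forced}, and set $r_j:=1/a+1+\sigma_j$ and $M_j:=M_{j-1}+b_jb_j^{\top}$.
\end{itemize}
Every $M_j$ is positive definite, because $1/a<1$. Moreover, $M_m=\sum_j(r_j-\sigma_j)b_jb_j^{\top}$. This proves the first assertion.

The number $\rho_j$ depends only on $\sigma_1,\dots,\sigma_{j-1}$. By the matrix determinant lemma, an unforced step changes $\ln\det M$ by $\ln(1-\sigma_j\rho_j)$, whose conditional expectation is $\frac12\ln(1-\rho_j^2)\ge-1/a^2$. A forced step increases it by $\ln(1+\rho_j)\ge1/(2a)$. The total change is at most $\nu\ln(a+1)\le a\nu$, since $(a+1)M_0-M_m$ is positive semidefinite. Hence the number $t$ of forced steps satisfies $\Ex[t]/(2a)-m/a^2\le a\nu$, that is, $\Ex[t]\le2m/a+2a^2\nu$. Finally, $\sum_jr_j\le m/a+2t$.
\end{proof}

\section{Repairing random signs}\label{sec:signs}
This section proves Theorem \ref{thm:signs}. Throughout, $a\ge16$ is a power of two and $K:=a^{13}$.

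We work with auxiliary graphs whose \emph{nodes} are labelled by vertices of $V$. Several nodes may have the same label, and a vertex of $V$ is labelled by itself. For a cut $B$, let $d(u,v):=1$ if $B$ contains the label of exactly one of $u$ and $v$, and $d(u,v):=0$ otherwise. The function $d$ satisfies the triangle inequality. For an edge set or subgraph $X$, let $d(X)$ be the sum of $d$ over its edges. \emph{Nothing that we construct depends on $B$, and every inequality involving $d$ holds for all $B$ at once.}

Each link gets two nodes of its own, called its \emph{ends}, which are labelled by its end-vertices. A \emph{carrier} is a tree on labelled nodes in which every degree is $1$ or $3$. A carrier with $b$ leaves has $2b-2$ nodes and $2b-3$ edges. A \emph{state} of a carrier $T$ is a random function $D:E(T)\to\{0,\dots,K-1\}$ such that each value $D(f)$ is uniformly distributed. The values need not be independent. We put
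\[
\Phi(T,D):=\sum_{f\in E(T)}(K+D(f))\,d(f),
\]
so that $0\le\Phi(T,D)\le2K\,d(T)$. The following lemma handles one cost scale. In its application, $Z$ consists of the ends of the more expensive links.

\begin{lemma}\label{lem:scale}
Let $T$ be a carrier with at most $N$ nodes. Suppose that its leaves are the ends of a set $L$ of links together with a set $Z$ of further nodes, where $2\le|Z|\le N/a^{23}$. We can deterministically compute a carrier $T'$ with leaf set $Z$ that has the following property.

Let $D'$ be a state of $T'$, and let $\sigma\in\{-1,1\}^L$ be uniformly random and independent of $D'$. From $D'$, $\sigma$ and fresh random bits, we can compute a state $D$ of $T$ and a vector $r\in[0,3K]^L$ such that $\Ex[\sum_er_e]\le76N/a$ and
\begin{equation}\label{eq:scale}
\sum_{e\in L}(\sigma_e-r_e)\,d(e)\ \le\ \Phi(T,D)-\Phi(T',D').
\end{equation}
Both computations take polynomial time.
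\end{lemma}

We construct $T'$ in Section \ref{sec:skeleton} and classify the links in Section \ref{sec:classify}. These two steps do not look at $\sigma$ or $D'$. Section \ref{sec:two-kinds} treats the two main classes of links and proves Lemma \ref{lem:scale}. Section \ref{sec:scales} derives Theorem \ref{thm:signs}.

\subsection{The skeleton}\label{sec:skeleton}
Let $H$ be the graph obtained from $T$ by adding each link of $L$ as an edge between its two ends. Then $H$ has maximum degree at most $3$, and the nodes of $Z$ have degree one. Give length $1$ to the edges of $T$ and length $a^{14}$ to the links. These lengths are unrelated to $d$.

A \emph{skeleton} is a subtree of $H$ whose leaf set is $Z$. Its \emph{key paths} are its maximal paths whose interior nodes have degree two in the skeleton. There are $2|Z|-3$ of them. Deleting the edges and interior nodes of a key path $P$ leaves two subtrees, which we call the \emph{sides} of $P$.

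\medskip
\noindent\fbox{\begin{minipage}{0.95\linewidth}
\textbf{Build-Skeleton$(T,L,Z)$}
\begin{enumerate}\setlength{\itemsep}{3pt}
\item Let $\cS$ be the minimal subtree of $T$ containing $Z$.
\item While some key path $P$ of $\cS$ is longer than a shortest path in $H$ between the two sides of $P$, replace $P$ by such a shortest path.
\item Return $\cS$, and the carrier $T'$ obtained from $\cS$ by replacing every key path by a single edge.
\end{enumerate}
\end{minipage}}
\medskip

A shortest path between the two sides meets them only in its end nodes, and an end node of $P$ outside $Z$ keeps degree at least two. So each replacement produces a skeleton. The length of $\cS$ is an integer that starts below the number of nodes of $T$ and decreases in each iteration. Hence the procedure runs in polynomial time, and
\begin{equation}\label{eq:few-links}
|L\cap E(\cS)|\le N/a^{14}.
\end{equation}

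A node of $\cS$ is \emph{deep} if it lies on a key path and its distance along that path to each of the two end nodes exceeds $3a^{14}$. Each key path has at most $2(3a^{14}+1)\le7a^{14}$ nodes that are not deep. So $\cS$ has at most $14a^{14}|Z|$ such nodes.

\begin{claim}\label{claim:deep}
Let $u$ be a deep node on a key path $P$. Every node $v$ of $\cS$ at distance at most $3a^{14}$ from $u$ in $H$ is an interior node of $P$.
\end{claim}
\begin{proof}
Otherwise $v$ belongs to one side of $P$. Start at the end node of $P$ on the other side, follow $P$ to $u$, and take a shortest path from $u$ to $v$. This walk joins the two sides and is shorter than $P$, contradicting termination of Step 2.
\end{proof}

An \emph{interval} is a subpath of a key path, possibly a single node. The \emph{excess} of an interval $I$ with end nodes $u,v$ is $\exc(I):=d(I)-d(u,v)\ge0$. All our errors will be charged to
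\begin{equation}\label{eq:Delta}
\Delta:=d(E(T)\setminus E(\cS))+\sum_{P\text{ key path}}\exc(P)\ =\ d(T)-d(T')+d(L\cap E(\cS)).
\end{equation}
The equality holds because the excesses of the key paths sum to $d(\cS)-d(T')$.

\begin{claim}\label{claim:excess}
If each edge of $\cS$ lies in at most $b$ members of a family of intervals, counted with multiplicity, then their excesses sum to at most $b\Delta$.
\end{claim}
\begin{proof}
The intervals on a key path $P$ can be split into $b$ subfamilies, each consisting of edge-disjoint intervals. Replace every interval of one subfamily by a single step between its end nodes. This gives a walk between the end nodes of $P$ whose $d$-value is $d(P)$ minus the total excess of the subfamily. By the triangle inequality, that total excess is at most $\exc(P)$.
\end{proof}

\subsection{Classifying the links}\label{sec:classify}
Consider the forest obtained from $T$ by deleting the edges that belong to $\cS$. Each of its components contains a node of $\cS$, since $T$ is connected. A component with fewer than $a^8$ nodes is a \emph{small cell}, and we fix one of its nodes in $\cS$ as its \emph{anchor}. We split the other components by Proposition \ref{prop:partition} into subtrees with between $a^8$ and $3a^8$ nodes, called \emph{large cells}. The cells partition the nodes of $T$, so a node is the anchor of at most one cell, and there are at most $N/a^8$ large cells.

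For a link $e$, let $C_e$ and $C'_e$ be the cells containing its ends. Every node is an end of at most one link, so
\begin{equation}\label{eq:cells}
\sum_{e\in L}\bigl(d(C_e)+d(C'_e)\bigr)\le3a^8\,d(E(T)\setminus E(\cS))\le3a^8\Delta .
\end{equation}

A link is \emph{marginal} if one of its ends lies in a small cell whose anchor is not deep. There are at most $14a^{14}|Z|\cdot a^8\le14N/a$ marginal links. The other links are of three types.
\begin{enumerate}
\item[(i)] \emph{Both ends lie in large cells.}
\item[(ii)] \emph{Both ends lie in small cells.} The two anchors are deep and at distance at most $2a^8+a^{14}\le3a^{14}$ in $H$. By Claim \ref{claim:deep}, they are the end nodes of an interval $I_e$. The link $e$ is \emph{short} if $I_e$ has fewer than $a^4$ edges, and \emph{long} otherwise.
\item[(iii)] \emph{One end lies in a small cell and the other in a large cell $W$.} Let $L_W$ be the set of these links for a given $W$, and suppose it is non-empty. The anchors of their small cells are deep and pairwise at distance at most $5a^8+2a^{14}\le3a^{14}$. By Claim \ref{claim:deep}, they lie on one key path. Let $I_W$ be the smallest interval containing them.
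\end{enumerate}

The \emph{detours} are the intervals $I_e$ of the long links and the intervals $I_W$ that have at least $a^4$ edges. The \emph{support} of the detour $I_e$ is $\{e\}$. The support of the detour $I_W$ consists of two links of $L_W$ whose small cells are anchored at the two end nodes of $I_W$. Different detours have disjoint supports. If a detour has end nodes $u,v$ and support $Q_0$, then the triangle inequality gives
\begin{equation}\label{eq:support}
d(u,v)\le\sum_{e\in Q_0}\bigl(d(e)+d(C_e)+d(C'_e)\bigr).
\end{equation}
Let $Y$ be the set of edges of $\cS$ that lie in some detour, and let $X:=(E(T)\setminus E(\cS))\cup Y$.

\begin{claim}\label{claim:X}
We can compute a set $Q\subseteq L$ with $|Q|\le4N/a^4$ and $d(X)\le d(Q)+4a^8\Delta$.
\end{claim}
\begin{proof}
Let $\cD$ be an inclusion-minimal family of detours that covers $Y$. Among three intervals with a common edge, one is covered by the other two. So every edge lies in at most two members of $\cD$, and hence $|\cD|\le2N/a^4$. Let $Q$ be the union of their supports. By Claim \ref{claim:excess}, \eqref{eq:support} and \eqref{eq:cells},
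\[
d(Y)\le\sum_{I\in\cD}d(I)\le2\Delta+d(Q)+3a^8\Delta .
\]
Now add $d(E(T)\setminus E(\cS))\le\Delta$.
\end{proof}

A node is \emph{rich} if its component in the graph $(V(T),X)$ has at least $a^3$ nodes. Let $\Lshort$ be the set of short links. Let $\Lrich$ be the set of links that are neither marginal nor short and have two rich ends. Let $\Lrest:=L\setminus(\Lshort\cup\Lrich)$.

\begin{claim}\label{claim:rest}
$|\Lrest|\le15N/a$.
\end{claim}
\begin{proof}
All nodes of a cell are rich if the cell has at least $a^3$ nodes, or if it is anchored on a detour. So $\Lrich$ contains the links of type (i), the long links, and every set $L_W$ for which $I_W$ is a detour. A non-marginal link of $\Lrest$ therefore belongs to a set $L_W$ for which $I_W$ has at most $a^4$ nodes, and its small cell has fewer than $a^3$ nodes. There are at most $a^7$ such links for each $W$, and at most $N/a$ in total. Adding the marginal links proves the claim.
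\end{proof}

\subsection{Rich links and short links}\label{sec:two-kinds}
\begin{claim}\label{claim:rich}
From $\sigma$ we can compute $r'\in[0,3]^{\Lrich}$ with $\Ex[\sum_er'_e]\le9N/a$ and
\[
\sum_{e\in\Lrich}(\sigma_e-r'_e)\,d(e)\le12a^3d(Q)+48a^{11}\Delta .
\]
\end{claim}
\begin{proof}
Take a spanning tree of each component of $(V(T),X)$ that has at least $a^3$ nodes. Split it by Proposition \ref{prop:partition} into \emph{groups} with between $a^3$ and $3a^3$ nodes, and choose a centre in each group. There are at most $N/a^3$ centres. For $e\in\Lrich$, let $\bar e$ join the centres of the groups that contain the ends of $e$. Moving one end to its centre changes $d(e)$ by at most the $d$-value of that group, and a group contains at most $3a^3$ ends. Hence
\[
\sum_{e\in\Lrich}|d(e)-d(\bar e)|\le3a^3d(X).
\]
Apply Lemma \ref{lem:spectral} to the edges $\bar e$ on the centres, and call the result $r'$. Then $\Ex[\sum_er'_e]\le5N/a+4N/a$. Taking $y$ to be the indicator of the centres labelled in $B$ gives $\sum_e(\sigma_e-r'_e)d(\bar e)\le0$. Since $|\sigma_e-r'_e|\le4$, the sum in the claim is at most $12a^3d(X)$. Claim \ref{claim:X} finishes the proof.
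\end{proof}

We turn to the short links. For an edge $f$ of $\cS$, let $g(f)$ be the edge of $T'$ that replaces the key path containing $f$. Define
\[
\mu_f:=|\{e\in\Lshort:f\in I_e\}|\qquad\text{and}\qquad w_f:=\sum_{e\in\Lshort:\,f\in I_e}\sigma_e .
\]
Orient the key path of $f$. If $f\in I_e$, then the first node of $I_e$ is among the $a^4$ nodes preceding $f$, and it anchors a small cell that contains an end of $e$. Thus $|w_f|\le\mu_f\le a^{12}$.

For a short link $e$, the triangle inequality gives $|d(e)-d(I_e)|\le d(C_e)+d(C'_e)+\exc(I_e)$. By \eqref{eq:cells} and Claim \ref{claim:excess},
\begin{equation}\label{eq:parallel}
\sum_{e\in\Lshort}|d(e)-d(I_e)|\le(3a^8+a^{12})\Delta\le2a^{12}\Delta .
\end{equation}

Let $\phi:\Z\to\{0,\dots,K-1\}$ be the function with period $2K$ such that $\phi(t)=t$ for $0\le t<K$ and $\phi(-1-t)=\phi(t)$ for all $t$. In particular, $\phi(t)=2K-1-t$ for $K\le t<2K$. Set
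\[
D(f):=\phi\bigl(D'(g(f))+w_f\bigr)\qquad\text{for every edge $f$ of $\cS$}.
\]
For $f\in E(T)\setminus E(\cS)$, choose $D(f)$ uniformly using fresh random bits.

\begin{claim}\label{claim:state}
Every $D(f)$ is uniformly distributed. So the restriction of $D$ to $E(T)$ is a state of $T$.
\end{claim}
\begin{proof}
Let $f$ be an edge of $\cS$ and $U:=D'(g(f))$. The variable $w_f$ is symmetric about zero and independent of $U$. So $\phi(U+w_f)$ has the same distribution as $\phi(U-w_f)=\phi(-1-U+w_f)$. It therefore has the distribution of $\phi(U^*+w_f)$, where $U^*$ is uniform on $\{-K,\dots,K-1\}$ and independent of $w_f$. Now $U^*+w_f$ is uniform modulo $2K$, and $\phi$ takes every value twice per period.
\end{proof}

Call a key path \emph{hot} if the corresponding edge $g$ of $T'$ has $D'(g)\ge K-a^{12}$. This has probability $1/a$. Let $\Lhot$ be the set of short links whose interval lies on a hot key path. Then $\Ex[|\Lhot|]\le N/a$.

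\begin{claim}\label{claim:short}
We have
\[
\sum_{e\in\Lshort}\sigma_ed(e)+\sum_{g\in E(T')}D'(g)d(g)\le\sum_{f\in E(\cS)}D(f)d(f)+2d(\Lhot)+6a^{12}\Delta .
\]
\end{claim}
\begin{proof}
Let $t_f:=D'(g(f))+w_f$. The $d$-value of an edge of $T'$ is at most that of its key path. Together with \eqref{eq:parallel}, this shows that the left side is at most $\sum_{f\in E(\cS)}t_fd(f)+2a^{12}\Delta$.

If $t_f<K$, then $t_f\le D(f)$. If $t_f\ge K$, then $f$ is on a hot key path and $t_f<2K$, so $t_f-D(f)=2(t_f-K)+1\le2\mu_f$. Hence
\[
\sum_{f\in E(\cS)}(t_f-D(f))\,d(f)\le2\sum_{e\in\Lhot}d(I_e)\le2d(\Lhot)+4a^{12}\Delta,
\]
where the last step uses \eqref{eq:parallel} again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:scale}]
Extend $r'$ by zeros, and define
\[
r:=r'+\mathbf 1_{\Lrest}+2\cdot\mathbf 1_{\Lhot}+12a^3\cdot\mathbf 1_Q+2K\cdot\mathbf 1_{L\cap E(\cS)} .
\]
Every entry is at most $6+12a^3+2K\le3K$. By Claims \ref{claim:X}--\ref{claim:rich}, the bound on $\Ex[|\Lhot|]$, and \eqref{eq:few-links}, the five terms have expected sums at most $9N/a$, $15N/a$, $2N/a$, $48N/a$ and $2N/a$. The total is $76N/a$.

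Add the inequalities of Claims \ref{claim:rich} and \ref{claim:short} to $\sum_{e\in\Lrest}\sigma_ed(e)\le d(\Lrest)$. As $a\ge16$, we have $48a^{11}+6a^{12}\le K$. Therefore
\[
\sum_{e\in L}(\sigma_e-r_e)d(e)\le\sum_{f\in E(\cS)}D(f)d(f)-\sum_{g\in E(T')}D'(g)d(g)+K\Delta-2K\,d(L\cap E(\cS)).
\]
The first sum on the right is at most $\sum_{f\in E(T)}D(f)d(f)+K\,d(L\cap E(\cS))$. By \eqref{eq:Delta}, we have $K\Delta=K\,d(T)-K\,d(T')+K\,d(L\cap E(\cS))$. Substituting these two facts gives \eqref{eq:scale}.
\end{proof}

\subsection{Combining the scales}\label{sec:scales}
\begin{proof}[Proof of Theorem \ref{thm:signs}]
Number the links $e_1,e_2,\dots$ in order of non-increasing cost. For $t\ge0$, let \emph{block} $t$ be $L_t:=\{e_j:2^t\le j<2^{t+1}\}$. Let $s:=23\log_2a$, so that $2^s=a^{23}$. Group the non-empty blocks into at most $s$ \emph{chains} according to $t\bmod s$.

Fix one chain, and write its blocks as $L^{(0)},\dots,L^{(b)}$, where $L^{(i)}=L_{t_0+is}$ and $0\le t_0<s$. We first build a carrier $T^{(b)}$ whose leaves are the ends of all links in the chain. Attach each end to its label in $T_0$ by a pendant edge. Split every node of degree more than $3$ into a tree of nodes with the same label and degree at most $3$. Keep the minimal subtree containing the ends, and suppress its nodes of degree two. The edges created in the first two steps have $d$-value zero, and the remaining steps do not increase the $d$-value. So $d(T^{(b)})\le d(T_0)$.

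For $i=b,b-1,\dots,1$, apply the first part of Lemma \ref{lem:scale} to the carrier $T^{(i)}$ and the links $L^{(i)}$, with $Z$ being the set of ends of $L^{(0)}\cup\dots\cup L^{(i-1)}$. Call the resulting carrier $T^{(i-1)}$. To check the hypotheses, let $t:=t_0+is$ and $N:=8\cdot2^t$. The carrier $T^{(i)}$ has fewer than $4\cdot2^t$ leaves, and hence at most $N$ nodes. Also $2\le|Z|\le4\cdot2^{t-s}\le N/a^{23}$.

Next, choose a state $D^{(0)}$ of $T^{(0)}$ using fresh random bits. For $i=1,\dots,b$, apply the second part of Lemma \ref{lem:scale} to obtain a state $D^{(i)}$ of $T^{(i)}$ and the entries of $r$ on $L^{(i)}$. This is allowed because $D^{(i-1)}$ depends only on fresh bits and on the signs of earlier blocks of the chain. The inequalities \eqref{eq:scale} telescope to
\[
\sum_{i=1}^b\ \sum_{e\in L^{(i)}}(\sigma_e-r_e)d(e)\le\Phi(T^{(b)},D^{(b)})\le2K\,d(T_0).
\]
On the first blocks of the chains we set $r_e:=0$. These blocks contain fewer than $a^{23}$ links altogether, and every link satisfies $d(e)\le d(T_0)$. Summing over all chains,
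\[
\sum_{e\in L}(\sigma_e-r_e)d(e)\le(a^{23}+2sK)\,d(T_0)\le2a^{23}d(T_0).
\]
This holds for every cut, so $\sigma\preceq r+2a^{23}T_0$.

It remains to bound the cost. Consider a non-empty block $t\ge s$. Each of its links costs at most $c(e_{2^t})$, and $2^tc(e_{2^t})\le2c(L_{t-1})$. So the expected cost of $r$ on this block is at most $(76\cdot8\cdot2^t/a)\,c(e_{2^t})\le1216\,c(L_{t-1})/a$. Summing over $t$ completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:sample} and \ref{thm:round}}\label{sec:round}
We first replace the tree in Theorem \ref{thm:signs} by a connector $h$. Take the convex combination of trees from Theorem \ref{thm:packing}. Apply Theorem \ref{thm:signs} to each tree with the \emph{same} signs $\sigma$, and form the same convex combination of the resulting vectors. This gives $r\in[0,3a^{13}]^L$ with
\begin{equation}\label{eq:connector}
\sigma\preceq r+4a^{23}h\qquad\text{and}\qquad\Ex[c(r)]\le1300\,c(L)/a .
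\end{equation}
Throughout this section, $b:=\lceil\log_2(2|E|)\rceil$. We also use that a non-negative vector $y$ whose entries sum to at most $\theta$ satisfies $y\preceq\theta h$.

\begin{proof}[Proof of Theorem \ref{thm:sample}]
Round each entry of $x$ down to a multiple of $2^{-b}$, and call the result $x^{(b)}$. Then $x\preceq x^{(b)}+h$. For $j=b,b-1,\dots,1$, let $L_j$ be the set of edges on which $x^{(j)}$ is an odd multiple of $2^{-j}$. Choose independent uniform signs $\sigma^{(j)}$ on $L_j$, extend them by zeros, and put
\[
x^{(j-1)}:=x^{(j)}-2^{-j}\sigma^{(j)} .
\]
The entries of $x^{(j-1)}$ are multiples of $2^{-(j-1)}$ in $[0,1]$, so $x^{(0)}$ is the indicator vector of a set $R$. The coordinates evolve independently, each is a martingale, and a zero coordinate stays zero. This proves property 1.

Let $a_j$ be the smallest power of two that is at least $2600j^2/\eps$. Conditioned on $x^{(j)}$, apply \eqref{eq:connector} to $L_j$, $\sigma^{(j)}$ and $a_j$, and call the result $r^{(j)}$. Put $r:=\sum_j2^{-j}r^{(j)}$. It is supported on the support of $x$, and
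\[
x\preceq h+R+\sum_j2^{-j}\sigma^{(j)}\preceq R+r+\Bigl(1+\sum_j2^{-j}\cdot4a_j^{23}\Bigr)h .
\]
Since $\sum_{j\ge1}2^{-j}j^{46}$ converges, the coefficient of $h$ is at most some $\kappa(\eps)=O(\eps^{-23})$. That coefficient also bounds the entries of $r$. This proves property 2.

Finally, $c(L_j)\le2^jc(x^{(j)})$ and $\Ex[c(x^{(j)})]\le c(x)$. Hence
\[
\Ex[c(r)]\le\sum_j\frac{1300\,c(x)}{a_j}\le\sum_j\frac{\eps\,c(x)}{2j^2}\le\eps\,c(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:round}]
Let $\kappa:=\kappa(1/4)\ge1$, which is an absolute constant, and let $\theta_i:=2^{-i}\eta/(4\kappa)$. The algorithm is as follows.

\medskip
\noindent\fbox{\begin{minipage}{0.95\linewidth}
\textbf{Round$(x,h,\eta)$}
\begin{enumerate}\setlength{\itemsep}{3pt}
\item Set $y^{(0)}:=x$.
\item For $i=0,1,\dots,b-1$:
\begin{enumerate}\setlength{\itemsep}{3pt}
\item[(i)] Let $A_i:=\{e:y^{(i)}_e>\theta_i\}$.
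\item[(ii)] Apply Theorem \ref{thm:sample} with $\eps=1/4$ to the vector that equals $y^{(i)}/\theta_i$ outside $A_i$ and zero on $A_i$. Let $R_i$ and $r^{(i)}$ be the output.
\item[(iii)] Set $y^{(i+1)}:=\theta_ir^{(i)}$.
\end{enumerate}
\item Return $F:=\bigcup_i(A_i\cup R_i)$.
\end{enumerate}
\end{minipage}}
\medskip

There are $O(\log|E|)$ iterations, so the running time is polynomial. The set $F$ lies in the support of $x$.

We now show feasibility. Write $y|_A$ for the vector that equals $y$ on $A$ and zero elsewhere. Iteration $i$ gives
\[
y^{(i)}\preceq y^{(i)}|_{A_i}+\theta_iR_i+y^{(i+1)}+\kappa\theta_ih ,
\]
and every entry of $y^{(i+1)}$ is at most $\kappa\theta_i$. In particular, the entries of $y^{(b)}$ sum to at most $|E|\kappa\theta_{b-1}\le\eta/2$. Also $\sum_i\kappa\theta_i\le\eta/2$. Summing over the iterations yields $x\preceq w+\eta h$, where
\[
w:=\sum_i\bigl(y^{(i)}|_{A_i}+\theta_iR_i\bigr).
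\]
The vector $w$ is supported on $F$, so it suffices to show that $w\le1$. An edge $e\in A_0$ belongs neither to $R_0$ nor to the support of any later $y^{(i)}$, so $w_e=x_e\le1$. Every other edge has $w_e\le\sum_i(\kappa\theta_i+\theta_i)\le\eta\le1$.

For the cost, Theorem \ref{thm:sample} gives $\Ex[c(y^{(i+1)})]\le\Ex[c(y^{(i)})]/4$ and $\Ex[c(A_i\cup R_i)]\le\Ex[c(y^{(i)})]/\theta_i$. Hence $\Ex[c(F)]\le\sum_i4^{-i}c(x)/\theta_i\le8\kappa\,c(x)/\eta$.
\end{proof}

\section{Proof of Theorem \ref{thm:arbitrary}}\label{sec:arbitrary}
\begin{proof}[Proof of Theorem \ref{thm:arbitrary}]
The vector $h:=x/\lambda$ is a connector.

\emph{Part 1.} Given any $y\in\R^E_{\ge0}$, we may keep $\lfloor y\rfloor$ and apply Theorem \ref{thm:round} with $\eta=1$ to the fractional part. This gives an integral vector $z(y)\ge0$ with $y\preceq z(y)+h$ and expected cost $O(c(y))$. As $h\le x$, we have $x\preceq z(2x)$. This proves the statement when $\lambda$ is bounded by a constant.

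For larger $\lambda$, choose a rational $\eps=\Theta(\lambda^{-1/24})$ with $\eps\le1/2$ and $\kappa(\eps)+1\le\eps\lambda$. This is possible because $\kappa(\eps)=O(\eps^{-23})$. Let $y:=(1+\eps)x$, and apply Theorem \ref{thm:sample} to the fractional part of $y$ to obtain $R$ and $r$. Put $z:=\lfloor y\rfloor+R+z(r)$. Then
\[
(1+\eps)x\preceq z+(\kappa(\eps)+1)h\preceq z+\eps x,
\]
so $x\preceq z$. Moreover, $\Ex[c(z)]\le c(y)+O(\eps\,c(y))=(1+O(\eps))\,c(x)$.

\emph{Part 2.} Let $\beta:=\gamma+2$ and $A:=\{e:x_e\ge1/\beta\}$. Apply Theorem \ref{thm:round} with $\eta=1$ to $\beta x|_{E\setminus A}$ to obtain $F'$, and return $F:=A\cup F'$. The expected cost is $O(\beta)c(x)$.

Consider a cut $B$, and let $f:=\lfloor\min\{x(\delta(B)),\gamma\lambda\}\rfloor$. We may assume $|\delta_A(B)|<f$. Then $t:=x(\delta(B)\setminus A)\ge f-|\delta_A(B)|\ge1$, and $h(\delta(B))\le(|\delta_A(B)|+t)/\lambda\le\gamma+t\le(\gamma+1)t$. Hence $|\delta_{F'}(B)|\ge\beta t-(\gamma+1)t=t\ge f-|\delta_A(B)|$.
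\end{proof}

\section{Proof of Theorem \ref{thm:tier}}\label{sec:tier}
Let $\tier(e)$ be the smallest $i$ with $e\in E_i$. For a set $A\subseteq E$ and a cut $B$ that is deficient in $A$, define
\[
\rho_j(A,B):=\min_{i\ge j}\bigl(q_i-|\delta_A(B)\cap E_i|\bigr)\qquad\text{and}\qquad t_x(A,B):=\sum_{e\in\delta(B)\setminus A}\frac{x_e}{\rho_{\tier(e)}(A,B)} .
\]
The numbers $\rho_j(A,B)$ are integers, they are non-decreasing in $j$, and $1\le\rho_j(A,B)\le q_j$. We use the linear program
\begin{equation}\label{eq:LP}
\min\bigl\{c(x):\ x\in[0,1]^E,\ \ t_x(A,B)\ge1\text{ whenever $B$ is deficient in $A$}\bigr\}.
\end{equation}
For $x\in[0,1]^E$, define $h_x(e):=x_e/q_{\tier(e)}$. The constraints with $A=\emptyset$ say exactly that $h_x$ is a connector. If $B$ is deficient in $A$, then
\begin{equation}\label{eq:near-min}
h_x(\delta(B))\le\sum_{j=1}^k\frac{|\delta_A(B)\cap E_j|}{q_j}+t_x(A,B)<k+t_x(A,B).
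\end{equation}

\begin{lemma}\label{lem:LP}
The program \eqref{eq:LP} has value at most $OPT$, and it can be solved in polynomial time for fixed $k$.
\end{lemma}
\begin{proof}
Let $F$ be feasible, and let $B$ be deficient in $A$. For some $i$, the set $(\delta_F(B)\cap E_i)\setminus A$ has at least $q_i-|\delta_A(B)\cap E_i|$ edges. Every edge $e$ in this set has $\rho_{\tier(e)}(A,B)\le q_i-|\delta_A(B)\cap E_i|$. So the indicator vector of $F$ satisfies the constraint.

By the ellipsoid method, it suffices to separate over the constraints. Given $x\in[0,1]^E$, first test whether $h_x$ is a connector by computing a minimum cut. If it is, then by \eqref{eq:near-min} only cuts with $h_x(\delta(B))<k+1$ can give a violated constraint. List them by Theorem \ref{thm:enum}. For each listed $B$, try all possibilities for the numbers $|\{e\in\delta_A(B):\tier(e)=j\}|$, $j\in[k]$. There are at most $(|E|+1)^k$ possibilities. These numbers determine whether $B$ is deficient in $A$, and they determine all $\rho_j(A,B)$. Subject to them, $t_x(A,B)$ is smallest when $A$ takes, for each $j$, the edges $e\in\delta(B)$ with $\tier(e)=j$ that have the largest values $x_e$.
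\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tier}]
Let $\ell:=\lceil\log_2k\rceil+1$ and $\beta:=2k+2\ell(k+1)$. A \emph{dyadic range} is a non-empty set of the form $\{i2^s+1,\dots,(i+1)2^s\}\cap[k]$ with integers $i\ge0$ and $0\le s<\ell$. Every $j\in[k]$ lies in at most $\ell$ dyadic ranges, and every prefix $[i]$ of $[k]$ is a disjoint union of at most $\ell$ of them.

\medskip
\noindent\fbox{\begin{minipage}{0.95\linewidth}
\textbf{Tier-FGC}
\begin{enumerate}\setlength{\itemsep}{3pt}
\item Compute an optimum solution $x$ of \eqref{eq:LP}, and let $A:=\{e:x_e\ge1/\beta\}$.
\item For each dyadic range $I$, let $x^I$ equal $\beta x$ on $\{e\notin A:\tier(e)\in I\}$ and zero elsewhere. Let $F_I$ be the output of Round$(x^I,h_x,1)$.
\item Return $F:=A\cup\bigcup_IF_I$.
\end{enumerate}
\end{minipage}}
\medskip

The running time is polynomial for fixed $k$. By Theorem \ref{thm:round} and Lemma \ref{lem:LP}, the expected cost is $\beta c(x)+O(\ell\beta)c(x)=O(k\log^2(2k))\cdot OPT$.

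Suppose that some cut $B$ is deficient in $F$. Then it is deficient in $A$. Write $\rho_j:=\rho_j(A,B)$, $t:=t_x(A,B)\ge1$, and $\alpha:=h_x(\delta(B))$. By \eqref{eq:near-min}, we have $\alpha\le(k+1)t$. Let $m_i:=x((\delta(B)\cap E_i)\setminus A)$, which is non-decreasing in $i$. Split $[i]$ into at most $\ell$ disjoint dyadic ranges. The corresponding sets $F_I$ are disjoint subsets of $E_i\setminus A$, so
\[
\beta m_i-\ell\alpha\le|(\delta_F(B)\cap E_i)\setminus A|<q_i-|\delta_A(B)\cap E_i| .
\]
For $j\in[k]$, take the index $i\ge j$ that attains the minimum in the definition of $\rho_j$. This gives
\[
\beta m_j\le\beta m_i<\rho_j+\ell\alpha .
\]
Now group the indices $j\in[k]$ by the value $g=\lfloor\log_2\rho_j\rfloor\ge0$. If $j$ is the largest index in group $g$, then the edges whose tier lies in this group contribute at most
\[
\frac{m_j}{2^g}<\frac{2+2^{-g}\ell\alpha}{\beta}
\]
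to $t$. There are at most $k$ non-empty groups, and their values of $g$ are distinct. Therefore
\[
t<\frac{2k+2\ell\alpha}{\beta}\le\frac{2kt+2\ell(k+1)t}{\beta}=t,
\]
a contradiction. So $F$ is feasible.
\end{proof}

\section{Proof of Theorem \ref{thm:hard}}\label{sec:hard}
We reduce from vertex cover in partite hypergraphs, using the following result of Guruswami, Sachdeva, and Saket.

\begin{theorem}[\cite{GSS15}]\label{thm:GSS}
For all fixed $s\ge4$ and $\eps>0$, it is NP-hard to approximate minimum-weight vertex cover in $s$-uniform $s$-partite hypergraphs, with the partition given, within a factor of $s/2-1+1/(2s)-\eps$.
\end{theorem}

In the reduction, the first $s+1$ tiers force a deficient cut to cross each of $s+1$ paths exactly once. The last two tiers test whether the crossing positions describe a hyperedge.

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Let $s:=k-3$, and take an $s$-uniform $s$-partite hypergraph with at least one hyperedge. After adding isolated vertices, we may identify every part with $\{0,\dots,N-1\}$. Hyperedges are then tuples $(v_1,\dots,v_s)$. Let $W:=N^s$.

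Take two vertices, the \emph{poles}, and join them by internally disjoint paths $P_0,\dots,P_s$. Call the edges of these paths \emph{positions}. For $j\in[s]$, the path $P_j$ has one position for each vertex $v$ of part $j$, and its \emph{code} is $vN^{j-1}$. The path $P_0$ has one position for each hyperedge $(v_1,\dots,v_s)$, and its code is $-\sum_jv_jN^{j-1}$. Write $b(\pi)$ for the code of a position $\pi$, so $|b(\pi)|<W$.

Replace each position $\pi$ of $P_j$ by a bundle of parallel edges of cost zero, of which exactly $u_i(\pi)$ lie in $E_i$. Here
\[
u_i(\pi):=\begin{cases}
0&\text{if }i\le j,\\
2^j&\text{if }j<i\le s+1,\\
2^s+W+b(\pi)&\text{if }i=s+2,\\
2^s+3W-b(\pi)&\text{if }i=s+3.
\end{cases}
\]
These numbers are non-decreasing in $i$, so such bundles exist. At each position of $P_1,\dots,P_s$, add one more parallel edge in $E_k\setminus E_{k-1}$. We call it a \emph{vertex edge}, and its cost is the weight of the corresponding hypergraph vertex. The requirements are
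\[
q_i:=2^i\ \ (i\le s+1),\qquad q_{s+2}:=(s+1)(2^s+W)+1,\qquad q_{s+3}:=(s+1)(2^s+3W)+1 .
\]
They are non-decreasing, and the instance has polynomial size for fixed $k$.

We may assume that a solution $F$ contains all bundle edges, since they are free. A cut that crosses some $P_j$ at two or more positions has at least $2\cdot2^j=q_{j+1}$ edges of $E_{j+1}$, so it is not deficient. Every other cut separates the poles and crosses each $P_j$ at exactly one position $\pi_j$. Conversely, every choice of $\pi_0,\dots,\pi_s$ arises from a cut.

Consider such a cut. Let $b:=\sum_jb(\pi_j)$, and let $t$ be the number of vertex edges of $F$ at $\pi_1,\dots,\pi_s$. For $i\le s+1$, the cut has $\sum_{j<i}2^j=q_i-1$ edges of $F$ in $E_i$. It has $q_{s+2}-1+b$ edges of $F$ in $E_{s+2}$, and $q_{s+3}-1-b+t$ in $E_{s+3}$. So it is deficient exactly when $t\le b\le0$, that is, when $b=t=0$. By uniqueness of base-$N$ expansions, $b=0$ holds exactly when $\pi_1,\dots,\pi_s$ are the vertices of the hyperedge $\pi_0$.

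Thus $F$ is feasible if and only if its vertex edges form a vertex cover, and the cost of $F$ is the weight of that cover. Since $s/2-1=(k-5)/2$, the result follows from Theorem \ref{thm:GSS}.
\end{proof}

\section*{AI Disclosure}
The results and the text of this paper were produced by an AI system. The proofs have not been refereed or formally verified.

\end{document}
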